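\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spe}{sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Lattice Homotopy under Deformation]{Functoriality and Semicontinuity of Lattice Homology and Homotopy under Deformation}
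\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Analytic lattice cohomology categorifies the delta invariant of a curve singularity and the geometric genus of an isolated singularity of higher dimension.
We prove the conjecture of \'Agoston and N\'emethi that it is functorial under flat deformations of curves, which was known in cohomological degree zero.
The result holds for isolated Cohen--Macaulay singularities of any dimension, over any base, and on the level of doubly filtered homotopy types.
The proof realizes the lattice spaces of all the fibers inside one convex set of Hermitian operators.
We also show that the arithmetic genus of a normal surface singularity, which records the lowest weight of the topological lattice space, is upper semicontinuous.
In particular, elliptic singularities deform only to elliptic and rational ones.
\end{abstract}
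\maketitle
\tableofcontents

\section{Introduction}

Once a numerical invariant has been lifted to a homology theory, one would like its inequalities to lift to maps.
The delta invariant of a reduced curve singularity and the geometric genus of a normal surface singularity can only drop under a flat deformation.
\'Agoston and N\'emethi lifted these numbers to graded \(\Z[U]\)-modules \(\Hb^{\ast}=\bigoplus_q\Hb^q\), called analytic lattice cohomology \cite{ANsurf,ANhigh,ANcurves}.
They proposed that deformations should act on this theory as cobordisms act on Heegaard Floer homology.
For one-parameter deformations of curves they constructed a morphism on \(\Hb^0\) and a map of graded roots, and they left \(\Hb^{\geq 1}\) as a conjecture \cite[Section 1.3]{ANcurves}.
N\'emethi and Schefler restate the conjecture as the assertion that flat deformations induce nontrivial graded morphisms on the whole theory \cite[Section 1.1]{NS}.

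We prove this in every dimension.
The module \(\Hb^{\ast}(X)\) is computed from a doubly filtered space \(S(X)\), recalled in Section \ref{sec:cubes}, and we write \(\simeq\) for doubly filtered homotopy.
A fiber \(X_t\) below may have several singular points, and its delta invariant or geometric genus need not be constant.

\begin{theorem}\label{thm:main}
Let \((X_t)_{t\in T}\) be a flat family of reduced isolated Cohen--Macaulay singularities of dimension \(n\geq 1\) over a complex space \(T\), and let \(t\in T\).
For \(t'\) near \(t\) there are doubly filtered maps
\[\spe_{t',t}\colon S(X_{t'})\to S(X_t),\]
and hence degree zero \(\Z[U]\)-module morphisms \(\Hb^q(X_t)\to \Hb^q(X_{t'})\) for all \(q\geq 0\).
Furthermore:
\begin{enumerate}
\item Any two sets of auxiliary choices in the construction give doubly filtered homotopic maps for all \(t'\) sufficiently near \(t\), and \(\spe_{t,t}\simeq \mathrm{id}\).
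\item For \(t'\) near \(t\) and \(t''\) sufficiently near \(t'\), we have \(\spe_{t',t}\circ\spe_{t'',t'}\simeq \spe_{t'',t}\).
\item On a neighborhood of \(t\), the modules \(\Hb^q(X_{t'})\) are the stalks of a sheaf of graded \(\Z[U]\)-modules.
\end{enumerate}
\end{theorem}

All reduced curves and normal surfaces are Cohen--Macaulay, so they are covered without restriction.
For one-parameter families the map can be written down.
A lattice point \(l\) of \(S(X_t)\) determines an ideal \(F_t(l)\), and we let \(\Psi(l)\) be the vector of vanishing orders of the flat limit of these ideals, truncated as in Section \ref{subsec:disc}.

\begin{theorem}\label{thm:disc}
Let \(T\) be a disc and \(t\neq 0\) be small.
The assignment \(\Psi\) determines a weakly contractible space of doubly filtered maps \(S(X_t)\to S(X_0)\), all doubly filtered homotopic to \(\spe_{t,0}\).
This space contains the multilinear extension of \(\Psi\) over the cubes.
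For a product family, \(\spe_{t,0}\simeq\mathrm{id}\).
\end{theorem}

Example \ref{ex:H1} gives a deformation in which the geometric genus drops and the morphism on \(\Hb^1\) is nonzero.

Since a nonempty space cannot map to an empty one, Theorem \ref{thm:main} shows that the lowest weight of \(S(X_t)\) is semicontinuous.
We prove the corresponding statement for the topological lattice space of a normal surface singularity as well.
Its weight function is \(\chi(l)=-l\cdot(l+K)/2\), defined on the exceptional cycles of a resolution.
The lowest weight is recorded by Wagreich's \emph{arithmetic genus} \(p_a=\max_{l>0}(1-\chi(l))\) \cite{Wagreich}.
A singularity is rational exactly when \(p_a=0\) \cite{Artin}, and it is called elliptic when \(p_a=1\).

\begin{theorem}\label{thm:pa}
Let \((X_t)_{t\in T}\) be a flat deformation of a normal surface singularity \((X_0,o)\).
For \(t\) near \(0\), every singular point \(x\) of \(X_t\) satisfies \(p_a(X_t,x)\leq p_a(X_0,o)\), and
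\[\sum_{x}\max\{p_a(X_t,x)-1,\,0\}\leq \max\{p_a(X_0,o)-1,\,0\}.\]
In particular, an elliptic singularity deforms only to elliptic and rational singularities.
\end{theorem}

The rational case is classical, and follows from Elkik's semicontinuity theorem for the geometric genus \cite{Elkik}.
That theorem does not settle the elliptic case, since elliptic singularities can have arbitrarily large geometric genus.
We know of no earlier proof of Theorem \ref{thm:pa}.

Topological lattice cohomology was introduced by N\'emethi \cite{Nemethi} and identified with Heegaard Floer homology by Zemke \cite{Zemke}.
Our method comes from Niemi-Colvin's proof of invariance and naturality for knot lattice homotopy \cite{NC}.
There a doubly filtered lattice space is written as a homotopy colimit of \emph{subcontractible} pieces, meaning pieces equivalent to filtered points.
Two spaces with matching decompositions of this kind are related by a contractible space of maps, so the higher homotopies never have to be written out.
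In \cite{NC} this compares two resolutions of the same singularity.
Different fibers of a deformation usually have no simultaneous resolution, so we use it to compare a lattice space with a space defined without any resolution.

Section \ref{sec:sing} covers the singularity theory, including the one semicontinuity statement needed for Theorem \ref{thm:main}.
Section \ref{sec:cubes} constructs \(S(X)\) and checks that it agrees with the spaces in the literature.
In Section \ref{sec:contract} we decompose \(S(X)\) into subcontractible pieces and identify it with a space of Hermitian operators.
Section \ref{sec:special} proves Theorems \ref{thm:main} and \ref{thm:disc}.
Finally, Section \ref{sec:pa} proves Theorem \ref{thm:pa}, which needs a separate argument on a semistable model.

\subsection{Directions for Future Work}

We do not construct specialization maps for the topological lattice space.
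The proof of Theorem \ref{thm:pa} sends each lattice point of a nearby fiber to a lattice point of the special fiber without raising \(\chi\), and it would be interesting to extend this assignment over the cubes.
For plane curves, one could also compare \(\spe\) with the cobordism maps of link Floer homology.

\section{Isolated Singularities and Their Families}\label{sec:sing}

\subsection{Functions, Forms, and Resolutions}

A \emph{singularity} \(X\) will be a finite disjoint union of germs of reduced Cohen--Macaulay complex spaces of pure dimension \(n\geq1\), each smooth away from its base point.
Let \(\Oc\) be the product of the local rings and \(\omega\) the sum of the dualizing modules, whose elements we view as meromorphic \(n\)-forms.
Choose a resolution \(\pi\colon\tX\to X\), an isomorphism away from the base points, over which lies a simple normal crossing divisor with components \(E_1,\ldots,E_s\).
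For \(n=1\) this is the normalization, and the \(E_v\) are points.
The submodule \(\Omega=\pi_{\ast}\omega_{\tX}\) of \(\omega\) does not depend on \(\pi\), and we set
\[M=\omega/\Omega,\qquad p(X)=\dim_{\C}M.\]
The number \(p(X)\) is the total delta invariant if \(n=1\) and the total geometric genus otherwise.

We order vectors componentwise.
For \(u\in\Oc\), let \(\ord(u)\) be the vector of vanishing orders along the \(E_v\).
For \(\eta\in\omega\), let \(\pol(\eta)\in\Z^s_{\geq0}\) be the vector of pole orders, which depends only on the class of \(\eta\) in \(M\).
Put
\[c=\max_{\eta\in M}\pol(\eta),\qquad \nu(u)=\min(\ord(u),c),\qquad \nu(A)=\min_{u\in A}\nu(u)\]
for a linear subspace \(A\subseteq \Oc\).
A complex vector space is not a finite union of proper subspaces, so \(c\) and \(\nu(A)\) are each attained by a single element.
For \(u\in \Oc\) and \(\eta\in M\),
\begin{equation}\label{eq:kill}
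u\eta=0\iff \pol(\eta)\leq\nu(u).
\end{equation}

For \(l\in\Z_{\geq0}^s\) define
\begin{gather*}
F(l)=\{u\in\Oc : \ord(u)\geq l\},\qquad h(l)=\dim\Oc/F(l),\\
g(l)=\dim\{\eta\in M:\pol(\eta)\leq l\}.
\end{gather*}
Both \(h\) and \(g\) are nondecreasing.
By (\ref{eq:kill}), \(F(c)=\Ann M\) is the annihilator of a single element of \(M\), so \(h(c)\leq p(X)\).
Finally, let \(\gamma(A)=\dim\{\eta\in M: A\eta=0\}\).
The kernel and cokernel of an endomorphism of \(M\) have the same dimension, so (\ref{eq:kill}) gives
\begin{equation}\label{eq:gamma}
\gamma(A)=g(\nu(A))=\min_{u\in A}\dim M/uM.
\end{equation}

\subsection{Families}

\begin{definition}
A \emph{family} is a flat morphism \(f\colon\Xc\to T\) of complex spaces whose fibers are reduced and Cohen--Macaulay of pure dimension \(n\), together with a closed analytic subset \(\Sigma\subset\Xc\), finite over \(T\), outside of which \(f\) is smooth.
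We write \(X_t\) for the germ of \(f^{-1}(t)\) along \(\Sigma_t\), and mark the objects attached to it with \(t\).
\end{definition}

Every flat deformation of a singularity has such a representative, and \(\Sigma\) may be chosen to contain a given section.
We will use Grauert--Riemenschneider vanishing in the following form: if \(\Pi\) is a proper bimeromorphic map from a complex manifold \(Y\) to a reduced complex space, then \(R^i\Pi_{\ast}\omega_Y=0\) for \(i>0\) \cite{GR,Takegoshi}.
For \(u=0\) the next proposition is the known semicontinuity of \(p(X_t)\), and its proof follows that of Elkik \cite{Elkik}.

\begin{proposition}\label{prop:usc}
For any holomorphic function \(u\) on \(\Xc\), the function \(e(t)=\dim M_t/uM_t\) is upper semicontinuous on \(T\).
\end{proposition}
\begin{proof}
We induct on \(\dim T\), the case of dimension zero being trivial.
The statement is local, and a resolution of \(T_{\mathrm{red}}\) is proper and surjective, so we may assume that \(T\) is a manifold with coordinates \(t_1,\ldots,t_r\).
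Then \(\Xc\) is reduced and Cohen--Macaulay, and the coordinates identify the restriction of \(\omega_{\Xc}\) to \(X_t\) with \(\omega_t\).
Let \(\Pi\colon Y\to\Xc\) be a resolution which is an isomorphism off \(\Sigma\).
Put \(\Omega_{\Xc}=\Pi_{\ast}\omega_Y\), which does not depend on \(\Pi\), and let \(\Omega_t'\) be its image in \(\omega_t\).

First, \(\Omega_t\subseteq\Omega'_t\) for every \(t\).
To see this, center the coordinates at \(t\), let \(\Xc'=\{t_r=0\}\), and choose \(\Pi\) so that the strict transform \(Y'\) of \(\Xc'\) is smooth.
Because \(R^1\Pi_{\ast}\omega_Y=0\), each local section of \(\Omega_{\Xc'}=\Pi_{\ast}\omega_{Y'}\) is the residue of a section \(\theta\) of \(\Pi_{\ast}\omega_Y(Y')\).
It is therefore the restriction of \(t_r\theta\), which lies in \(\Omega_{\Xc}\).
Repeating this with the other coordinates gives the inclusion.

Second, let \(Z\subset T\) be the set of critical values of \(f\circ\Pi\).
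The critical points lie in \(\Pi^{-1}(\Sigma)\), which is proper over \(T\), so \(Z\) is analytic, and it is nowhere dense by Sard's theorem.
For \(t\notin Z\), the components of \(Y_t\) not contained in \(\Pi^{-1}(\Sigma)\) form a smooth modification of \(X_t\), and sections of \(\omega_Y\) restrict to holomorphic forms on it.
Hence \(\Omega'_t=\Omega_t\) for \(t\notin Z\).

Now \(f_{\ast}\bigl(\omega_{\Xc}/(\Omega_{\Xc}+u\omega_{\Xc})\bigr)\) is coherent, since the quotient is supported on \(\Sigma\).
Its fiber dimension \(e'(t)=\dim\omega_t/(\Omega_t'+u\omega_t)\) is upper semicontinuous.
We have shown that \(e'\leq e\), with equality off \(Z\).
Thus \(\{e\geq b\}=\{e'\geq b\}\cup\{t\in Z: e(t)\geq b\}\), which is closed by induction.
\end{proof}

We also record a standard consequence of generic smoothness.

\begin{lemma}\label{lem:strata}
After shrinking \(T\) around a given point, one can choose resolutions of all the \(X_t\) so that \(s\) and \(c\) are bounded.
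If \(n=2\), then \(T\) is moreover a finite union of differences of analytic sets, on each of which the function \(\chi\) on \(\Z^s\) is constant up to relabeling the \(E_v\).
\end{lemma}
\begin{proof}
Resolve \(T\), and then resolve the total space so that \(\Pi^{-1}(\Sigma)\) is a simple normal crossing divisor.
Outside a nowhere dense analytic subset of \(T\), the manifold \(Y\) and all strata of this divisor are smooth over \(T\).
There the \(Y_t\) are resolutions whose components and intersection numbers are locally constant.
Over a relatively compact part of \(T\), the number of components is bounded, and a finite set of generators of the relative dualizing sheaf has bounded poles along \(\Pi^{-1}(\Sigma)\).
Apply induction on the dimension to the subset that was removed.
\end{proof}

\section{A Cubical Construction of Analytic Lattice Homotopy}\label{sec:cubes}

\subsection{The Doubly Filtered Space}

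A \emph{doubly filtered space} is a space \(S\) with two integer valued functions \(h\) and \(g\).
Its \emph{weight} is \(w=h-g\), and we write
\[S_{a,b}=\{h\leq a,\ g\geq b\},\qquad S_k=\{w\leq k\}=\bigcup_{a-b=k}S_{a,b}.\]
A continuous map is \emph{doubly filtered} if it does not raise \(h\) or lower \(g\), and a doubly filtered homotopy is a homotopy through such maps.

\begin{definition}
The \emph{analytic lattice space} \(S(X)\) is the rectangle \([0,c]\subset\R^s\), divided into unit cubes, with
\[h(x)=h(\lceil x\rceil),\qquad g(x)=g(\lfloor x\rfloor).\]
The \emph{analytic lattice cohomology} is \(\Hb^q(X)=\bigoplus_kH^q(S(X)_k;\Z)\), where the \(k\)th summand has degree \(2k\) and \(U\) acts by restriction.
\end{definition}

Using homology or \(\pi_0\) in place of cohomology gives the lattice homology or the graded root, and a doubly filtered map acts on all three.
One may replace \([0,c]\) by \(\R^s_{\geq0}\), since the straight line homotopy from \(x\) to \(\min(x,c)\) is doubly filtered.

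If \(X\) has several base points, then \(S(X)\) is the product of the spaces of the individual germs, and the functions \(h\) and \(g\) add.
Each factor includes into the product by a doubly filtered map, because \(h(0)=g(0)=0\).
Theorem \ref{thm:main} therefore also gives morphisms \(\Hb^q(X_0,o)\to\Hb^q(X_t,o)\) for a deformation along a section, which is the setting of \cite{ANcurves}.

\subsection{Agreement with Earlier Definitions}

For curves, Rosenlicht duality gives \(g(l)=\sum_vl_v-h(l)\).
For \(n\geq2\), vanishing and Serre duality give \(g(l)=h^{n-1}(\Oc_l)\).
Thus \(w\) agrees on lattice points with the weights of \cite{ANsurf,ANhigh,ANcurves}.
Those papers weight a cube by the maximum over its vertices.
The following lemma, which rests on their combinatorial duality property, shows that this gives the same spaces \(S_k\).
It applies in particular to all curves and to all surfaces with rational homology sphere link.

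\begin{lemma}
Suppose that \(n=1\), or that no \(E_v\) carries a nonzero holomorphic \((n-1)\)-form.
For \(J\subseteq\{1,\ldots,s\}\) put \(E_J=\sum_{v\in J}E_v\).
Then the maximum of \(w\) on the vertices of the cube \([l,l+E_J]\) is \(h(l+E_J)-g(l)\).
\end{lemma}
\begin{proof}
The functions \(h\) and \(g\) cannot both change along an edge \([k,k+E_v]\).
Otherwise there would be a function \(u\in F(k)\) of order exactly \(k_v\) along \(E_v\), and a form \(\eta\) with \(\pol(\eta)\leq k+E_v\) and a pole of order exactly \(k_v+1\) along \(E_v\).
Then \(u\eta\) would have a simple pole along \(E_v\) and no other pole.
Its residue contradicts the hypothesis if \(n\geq2\), and the vanishing of the sum of residues on \(\omega\) if \(n=1\).

Choose \(J'\subseteq J\) minimal with \(F(l+E_{J'})=F(l+E_J)\).
For each \(v\in J'\), some element of \(F(l+E_{J'}-E_v)\) has order exactly \(l_v\) along \(E_v\).
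So \(h\) changes along every edge of \([l,l+E_{J'}]\), and \(g\) is constant on its vertices.
The vertex \(l+E_{J'}\) then attains the upper bound \(h(l+E_J)-g(l)\).
\end{proof}

N\'emethi and Schefler remove the hypothesis by doubling all the valuations \cite{NS}.
For the valuations of a resolution, their space is ours with each edge cut in half, so our results also apply to their definition.

\section{Contractible Spaces of Maps and the Operator Model}\label{sec:contract}

\subsection{Subcontractible Decompositions}

Niemi-Colvin shows that the homotopy coherent natural transformations into a diagram of subcontractible objects form an empty or contractible space \cite[Section 6.1]{NC}.
Our diagrams consist of subcomplexes and their intersections, so their unions are already their homotopy colimits.
In this case the principle is a form of the carrier lemma \cite{Bjorner}, and we include the proof.

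\begin{lemma}\label{lem:carrier}
Let \(D\) be a poset and \((A_d)_{d\in D}\) an increasing family of subcomplexes of a finite regular CW complex \(A\).
Suppose that for each cell \(\sigma\) there is a least \(d(\sigma)\) with \(\sigma\subseteq A_{d(\sigma)}\).
Let \((B_d)_{d\in D}\) be an increasing family of subspaces of \(B\), with \(B_d\) contractible whenever \(A_d\neq\emptyset\).
Then the space of maps \(A\to B\) taking each \(A_d\) into \(B_d\) is nonempty and weakly contractible.
\end{lemma}
\begin{proof}
For \(m\geq0\), we extend a family of such maps from \(\partial I^m\) to \(I^m\), one cell at a time in order of dimension.
When we reach \(\sigma\), the boundary of \(I^m\times\sigma\) has been mapped into the contractible space \(B_{d(\sigma)}\), so the map extends inside that space.
\end{proof}

We take \(D\) to be the set of pairs \((l,a)\), with \(l\) a lattice point of \([0,c]\) and \(a\in\Z_{\geq0}\), where \((l,a)\leq(l',a')\) means \(l\geq l'\) and \(a\leq a'\).
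Define
\[Q_{l,a}=\{x\in S(X): x\geq l,\ h(x)\leq a\}.\]
This subcomplex is empty if \(h(l)>a\), and otherwise it is star-shaped about \(l\).
So for fixed \(l\), the \(Q_{l,a}\) form a subcontractible filtered space.
The least index of a cube \([l,l']\) is \((l,h(l'))\), and
\begin{equation}\label{eq:Qcover}
S(X)_{a,b}=\bigcup_{g(l)\geq b}Q_{l,a}.
\end{equation}

\begin{definition}
An order preserving map \(\Psi\) from the lattice points of \(S(X)\) to those of \(S(X')\) is \emph{admissible} if \(h'(\Psi(l))\leq h(l)\) and \(g'(\Psi(l))\geq g(l)\) for all \(l\).
In that case \(\Mc(\Psi)\) is the space of maps \(S(X)\to S(X')\) taking each \(Q_{l,a}\) into \(Q'_{\Psi(l),a}\).
\end{definition}

\begin{lemma}\label{lem:admissible}
For admissible \(\Psi\), the space \(\Mc(\Psi)\) is weakly contractible, consists of doubly filtered maps, and contains the multilinear extension of \(\Psi\).
\end{lemma}
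\begin{proof}
The first claim is Lemma \ref{lem:carrier}, and the second follows from (\ref{eq:Qcover}).
The third holds because the extension sends \(x\) into the rectangle \([\Psi(\lfloor x\rfloor),\Psi(\lceil x\rceil)]\).
\end{proof}

\subsection{A Model without a Resolution}

A \emph{frame} for \(X\) is a finite dimensional Hermitian vector space \(V\) with a linear map \(V\to\Oc\) such that \(V\to\Oc/\Ann M\) is onto.
We apply \(\nu\) and \(\gamma\) to subspaces of \(V\) through this map.
Let \(\Delta(V)\) be the compact convex set of Hermitian operators \(P\) on \(V\) with \(0\leq P\leq1\).

\begin{definition}
The \emph{operator model} \(\Lambda(X)\) is the space \(\Delta(V)\) with
\[h(P)=\rank P,\qquad g(P)=\gamma(\im(1-P)).\]
\end{definition}

Only \(g\) depends on \(X\), and it depends only on how \(V\) acts on \(M\).
To compare the two models, for \(0\leq l\leq c\) let \(V(l)\) be the preimage of \(F(l)\) in \(V\), which has codimension \(h(l)\).
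Let \(P_l\) be the orthogonal projection onto \(V(l)^{\perp}\), and let \(\iota\colon S(X)\to\Lambda(X)\) be the multilinear extension of \(l\mapsto P_l\).

\begin{proposition}\label{prop:model}
The map \(\iota\) is a doubly filtered homotopy equivalence.
\end{proposition}
\begin{proof}
Consider the closed semialgebraic sets
\[C_{l,a}=\{P\in\Delta(V):\im(1-P)\subseteq V(l),\ \rank P\leq a\}.\]
The first condition says that \(P\) is the direct sum of the identity on \(V(l)^{\perp}\) and an operator \(P'\) on \(V(l)\), in which case \(\rank P=h(l)+\rank P'\).
Hence \(C_{l,a}\) is empty if \(h(l)>a\), and otherwise it is star-shaped about \(P_l\).
A subspace \(A\) lies in \(V(l)\) exactly when \(\nu(A)\geq l\), so by (\ref{eq:gamma}),
\begin{equation}\label{eq:Ccover}
\Lambda(X)_{a,b}=\bigcup_{g(l)\geq b}C_{l,a}.
\end{equation}
Triangulate \(\Delta(V)\) so that the finitely many sets \(C_{l,a}\) are subcomplexes \cite[Theorem 9.2.1]{BCR}.
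Each simplex has a least index, because \(C_{l,a}\cap C_{l',a'}=C_{\max(l,l'),\min(a,a')}\).

The operator \(\iota(x)\) is a convex combination of the \(P_k\) with \(\lfloor x\rfloor\leq k\leq\lceil x\rceil\).
So it vanishes on \(V(\lceil x\rceil)\), and \(\im(1-\iota(x))\subseteq V(\lfloor x\rfloor)\).
Therefore \(\iota(Q_{l,a})\subseteq C_{l,a}\).
Lemma \ref{lem:carrier} provides a map \(\kappa\colon\Lambda(X)\to S(X)\) with \(\kappa(C_{l,a})\subseteq Q_{l,a}\).
By the same lemma, \(\kappa\iota\) is homotopic to the identity through maps preserving every \(Q_{l,a}\), and \(\iota\kappa\) is homotopic to the identity through maps preserving every \(C_{l,a}\).
All these maps are doubly filtered by (\ref{eq:Qcover}) and (\ref{eq:Ccover}).
\end{proof}

We keep the notation \(C_{l,a}\) and \(\kappa\) from this proof.

\begin{remark}\label{rem:resolutions}
Given a second resolution of \(X\), marked with primes, the composite \(\kappa'\iota\) is an equivalence between the two lattice spaces.
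It lies in \(\Mc(\Theta)\) for the admissible map \(\Theta(l)=\nu'(F(l))\), because \(V(l)\subseteq V'(\Theta(l))\).
Its homotopy class is thus independent of the frame.
We use these equivalences to identify the lattice spaces of different resolutions.
\end{remark}

\subsection{Relation to Earlier Approaches}

Independence of the resolution is due to \'Agoston and N\'emethi \cite{ANsurf,ANhigh}.
The stronger fact that the homotopy types of the \(S_k\) depend only on \(M\) as a module over \(\Oc/\Ann M\) is due to N\'emethi and Schefler \cite{NS}, who add valuations one at a time.
What we need from Proposition \ref{prop:model} is that the ambient space \(\Delta(V)\) is compact and can be held fixed while \(X\) varies.
Describing flags of subspaces by Hermitian operators is classical; see for example \cite{Vassiliev}.

The idea of studying a deformation through the arrangement of subspaces \(F(l)\) belongs to \cite{ANcurves}, where it leads to the morphism on \(\Hb^0\) for curves.
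We claim no novelty for following these subspaces to their limits.
That paper works with a second complex built from the arrangement.
We state our results for the cubical complex and do not translate them into that second model.

\section{Specialization and Naturality}\label{sec:special}

\subsection{Constructing the Maps}

Fix a family and a point of \(T\).
After shrinking, Proposition \ref{prop:usc} with \(u=0\) bounds \(p(X_t)\) by some \(p\), and we may assume \(\Xc\subseteq\C^N\times T\).
Each \(\Oc_t/\Ann M_t\) is a quotient algebra of \(\C[z_1,\ldots,z_N]\) of dimension at most \(p\), so it is spanned by polynomials of degree at most \(p\).
Thus there is a Hermitian space \(V\), with a linear map to the holomorphic functions on \(\Xc\), which is a frame for every fiber.
Fix any such \(V\), and write \(\Lambda^t=\Lambda(X_t)\).
All these spaces have the same underlying set \(\Delta(V)\), and only the finitely many levels with \(0\leq a\leq\dim V\) and \(0\leq b\leq p\) need to be considered.

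\begin{lemma}\label{lem:closed}
The set \(\{(t,P):P\in\Lambda^t_{a,b}\}\) is closed in \(T\times\Delta(V)\).
Hence any open subset of \(\Delta(V)\) containing \(\Lambda^t_{a,b}\) also contains \(\Lambda^{t'}_{a,b}\) for all \(t'\) near \(t\).
\end{lemma}
\begin{proof}
The rank condition is closed.
Applying Proposition \ref{prop:usc} to \(\Xc\times V\to T\times V\) and its tautological function shows that \(e(t,v)=\dim M_t/vM_t\) is upper semicontinuous.
By (\ref{eq:gamma}),
\[g_t(P)=\min_{v\in V}e\bigl(t,(1-P)v\bigr).\]
This is an infimum of upper semicontinuous functions of \((t,P)\), so it is upper semicontinuous.
The last claim follows from the compactness of \(\Delta(V)\).
\end{proof}

\begin{definition}
A \emph{collapse for \(t\)} is a doubly filtered map \(r\colon\Lambda^t\to\Lambda^t\) with \(r\simeq\mathrm{id}\) such that, for all \((a,b)\), the interior \(O_{a,b}\) of \(r^{-1}(\Lambda^t_{a,b})\) contains \(\Lambda^t_{a,b}\).
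\end{definition}

To construct a collapse, triangulate \(\Delta(V)\) as in Proposition \ref{prop:model} and fix a positive \(\epsilon<1/(\dim\Delta(V)+1)\).
Send the point with barycentric coordinates \(x_i\) to the point with coordinates proportional to \(\max(x_i-\epsilon,0)\).
This map and its linear homotopy to the identity preserve every closed simplex.
It sends the open neighborhood \(\{x_i<\epsilon\text{ for all vertices }i\notin\sigma\}\) of a simplex \(\sigma\) into \(\sigma\), so it is a collapse.

By Lemma \ref{lem:closed}, the points \(t'\) with \(\Lambda^{t'}_{a,b}\subseteq O_{a,b}\) for all \((a,b)\) form an open neighborhood \(T_r\) of \(t\).
For \(t'\in T_r\), the map \(r\colon\Lambda^{t'}\to\Lambda^t\) is doubly filtered, and we define
\[\spe_{t',t}=\kappa_t\circ r\circ\iota_{t'}.\]
This is compatible with the identifications of Remark \ref{rem:resolutions}.

\subsection{Naturality}

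The next proposition computes \(\spe\) along a sequence, in a form that does not involve the collapse.

\begin{proposition}\label{prop:limit}
Let \(t_i\to t\).
Suppose that all the \(S(X_{t_i})\) are the same doubly filtered rectangle \(S\), with functions \(h\) and \(g\), and that \(V_{t_i}(l)\) converges to a subspace \(A(l)\) for each lattice point \(l\) of \(S\).
Let \(\Psi\) be an order preserving map from the lattice points of \(S\) to those of \(S(X_t)\) with
\[A(l)\subseteq V_t(\Psi(l)),\qquad g_t(\Psi(l))\geq g(l).\]
Then \(\Psi\) is admissible, and for large \(i\) the map \(\spe_{t_i,t}\) is doubly filtered homotopic to every element of \(\Mc(\Psi)\).
\end{proposition}
\begin{proof}
The subspaces \(A(l)\) decrease with \(l\) and have codimension \(h(l)\).
So \(h_t(\Psi(l))\leq h(l)\), and \(\Psi\) is admissible.
The maps \(\iota_{t_i}\) converge uniformly to the multilinear extension \(\iota_{\infty}\) of the projections onto the \(A(l)^{\perp}\).
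The calculation made for \(\iota\) in Proposition \ref{prop:model} gives \(\iota_{\infty}(Q_{l,a})\subseteq C^t_{\Psi(l),a}\).
In particular, \(\iota_\infty\colon S\to\Lambda^t\) is doubly filtered and \(\kappa_t\iota_{\infty}\in\Mc(\Psi)\).

The compact set \(\iota_{\infty}(S_{a,b})\) lies in the open set \(O_{a,b}\).
For large \(i\), the straight line homotopy from \(\iota_{t_i}\) to \(\iota_{\infty}\) therefore keeps \(S_{a,b}\) inside \(O_{a,b}\) for all \((a,b)\).
Hence \(r\iota_{t_i}\simeq r\iota_{\infty}\simeq\iota_{\infty}\) as maps to \(\Lambda^t\).
Compose with \(\kappa_t\) and apply Lemma \ref{lem:admissible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have \(\spe_{t,t}\simeq\kappa_t\iota_t\simeq\mathrm{id}\).
For the rest of (1), Remark \ref{rem:resolutions} lets us use the resolutions of Lemma \ref{lem:strata}.
Suppose that two sets of choices, with frames \(V\) and \(V'\), give maps that are not homotopic at each point of a sequence \(t_i\to t\).
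Since \(s\), \(c\), \(h\) and \(g\) are bounded, we may pass to a subsequence on which they are constant.
The sum \(V''=V\oplus V'\) is also a frame.
Passing to a further subsequence, we may assume that \(V_{t_i}(l)\), \(V'_{t_i}(l)\) and \(V''_{t_i}(l)\) converge to \(A(l)\), \(A'(l)\) and \(A''(l)\) for each \(l\).
Then \(A''(l)\) contains \(A(l)\) and \(A'(l)\).

Put \(\Psi(l)=\nu_t(A''(l))\).
Lemma \ref{lem:closed}, applied to the projections \(P_l\) for the frame \(V''\), gives \(g_t(\Psi(l))=\gamma_t(A''(l))\geq g(l)\).
So Proposition \ref{prop:limit} applies to both \(V\) and \(V'\) with the same \(\Psi\).
The two maps are then homotopic for large \(i\), a contradiction.

For (2), let \(t'\in T_r\), let \(r'\) be a collapse for \(t'\), and let \(H\) be a doubly filtered homotopy from the identity of \(\Lambda^{t'}\) to \(r'\).
The open set \(H^{-1}(O_{a,b})\) contains \(\Lambda^{t'}_{a,b}\times[0,1]\).
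By compactness and Lemma \ref{lem:closed}, it contains \(\Lambda^{t''}_{a,b}\times[0,1]\) for \(t''\) near \(t'\).
Then \(rH\) is a doubly filtered homotopy from \(r\) to \(rr'\) as maps \(\Lambda^{t''}\to\Lambda^t\), and
\[\spe_{t',t}\spe_{t'',t'}=\kappa_tr\,\iota_{t'}\kappa_{t'}\,r'\iota_{t''}\simeq\kappa_trr'\iota_{t''}\simeq\kappa_tr\iota_{t''}=\spe_{t'',t}.\]

For (3), Lemma \ref{lem:closed} shows that the projection \(\rho_k\) from \(\{(t',P):P\in\Lambda^{t'}_k\}\) to \(T\) is proper.
Its fibers are finite polyhedra.
By proper base change and Proposition \ref{prop:model}, the stalks of \(\bigoplus_kR^q\rho_{k\ast}\Z\) are the \(\Hb^q(X_{t'})\), and restriction from level \(k+1\) to level \(k\) supplies the action of \(U\).
\end{proof}

\subsection{One-Parameter Families}\label{subsec:disc}

Let \(T\) be a small disc.
After a base change \(t\mapsto t^m\), which does not change the fibers or the maps \(\spe\), we may choose a resolution \(\Pi\colon Y\to\Xc\) with the following property.
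For \(t\neq0\), the fiber \(Y_t\) resolves \(X_t\), and its divisors \(E_v\) are the fibers of prime divisors \(H_v\subset Y\) which are proper over \(T\).
The base change serves to remove the monodromy permuting the \(E_v\).

Let \(c\) be the vector of maximal pole orders of \(\omega_{\Xc}\) along the \(H_v\).
For \(0\leq l\leq c\), let \(\Fc(l)\subseteq\Oc_{\Xc}\) consist of the functions vanishing to order at least \(l\) along the \(H_v\), and let \(\Gc(l)\subseteq\omega_{\Xc}\) consist of the forms with poles of order at most \(l\) there.
The quotients \(\Oc_{\Xc}/\Fc(l)\) and \(\omega_{\Xc}/\Gc(l)\) are finite and torsion free over \(T\), so their direct images are vector bundles.
By generic flatness, after shrinking \(T\) their fibers at \(t\neq0\) are the corresponding quotients for \(X_t\).
In particular, the doubly filtered rectangle \(S(X_t)\) does not depend on \(t\neq0\).
The flat limit of the ideals \(F_t(l)\) is the image \(I(l)\) of \(\Fc(l)\) in \(\Oc_0\), and we define
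\[\Psi(l)=\nu_0(I(l)).\]

\begin{proof}[Proof of Theorem \ref{thm:disc}]
The map \(\Psi\) is order preserving.
The kernel of \(V\otimes\Oc_T\to f_{\ast}(\Oc_{\Xc}/\Fc(l))\) is a subbundle, since the target is torsion free, and its fiber at \(t\neq0\) is \(V_t(l)\).
So \(V_t(l)\) converges to a subspace \(A(l)\) which maps into \(I(l)\), and thus \(A(l)\subseteq V_0(\Psi(l))\).

Choose a section \(u\) of \(\Fc(l)\) near \(\Sigma_0\) with \(\nu_0(u)=\Psi(l)\).
For small \(t\neq 0\), Equation (\ref{eq:kill}) and Proposition \ref{prop:usc} give
\[g_0(\Psi(l))=\dim M_0/uM_0\geq\dim M_t/uM_t\geq g_t(l).\]
Proposition \ref{prop:limit} now applies to every sequence of nonzero \(t_i\to0\).
By Lemma \ref{lem:admissible}, \(\Mc(\Psi)\) is the required space of maps.
For a product family, \(\Psi(l)=\nu(F(l))\geq l\), so \(\Mc(\Psi)\) lies in \(\Mc(\mathrm{id})\), which contains the identity.
\end{proof}

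\begin{example}\label{ex:H1}
Consider the germs at the origin \(o\) of the surfaces
\[z^3+x^2y^2+y^{13}+x^{19}+tx^{13}=0.\]
They are Newton nondegenerate.
By \cite{MT}, \(M\) is the quotient of \(\Oc\) by the monomials whose exponent plus \((1,1,1)\) is interior to the Newton polyhedron.
This gives
\[M\cong\C[x,y,z]/(z,xy,x^{i+1},y^{j+1}),\]
where \((i,j)=(3,2)\) for \(t=0\) and \((i,j)=(2,2)\) otherwise.
The geometric genus drops from \(6\) to \(5\).
Take a frame of polynomials.
The module for \(t\neq0\) is a quotient of the module for \(t=0\), so by (\ref{eq:gamma}) the identity of \(\Delta(V)\) is a doubly filtered map \(\Lambda(X_t,o)\to\Lambda(X_0,o)\).
It represents the specialization map, since \(r\simeq\mathrm{id}\).

For \(1\leq\alpha\leq i\) and \(1\leq\beta\leq j\), the ideal \(J_{\alpha,\beta}=(z,xy,x^{\alpha},y^{\beta})\) has colength \(\alpha+\beta-1\) and \(\gamma(J_{\alpha,\beta})=\alpha+\beta\).
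Any subspace of the maximal ideal acting nontrivially on \(M\) lies in one of these ideals with the same value of \(\gamma\).
So the set \(\{w\leq0\}\) consists of two isolated points, of ranks \(0\) and \(i+j+1\), together with the union of the sets
\[B_{\alpha,\beta}=\{P:\im(1-P)\subseteq J_{\alpha,\beta},\ \rank P\leq\alpha+\beta\}.\]
An intersection of these sets is nonempty exactly when \(\max\alpha+\max\beta-1\leq\min(\alpha+\beta)\), and it is then star-shaped.
The simplices of the nerve are therefore the subsets of the triples \(\{(\alpha,\beta),(\alpha-1,\beta),(\alpha,\beta-1)\}\), and the nerve collapses to the grid graph on \(i\times j\) vertices.
The sets \(B_{\alpha,\beta}\) do not depend on \(t\), so specialization includes the \(2\times2\) grid into the \(3\times2\) grid.
In degree zero, \(\Hb^1(X_0,o)\to\Hb^1(X_t,o)\) is thus a surjection \(\Z^2\to\Z\).
\end{example}

\section{Semicontinuity of the Arithmetic Genus}\label{sec:pa}

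Now let \(n=2\), and let \(m(X)\) be the minimum of \(\chi\) over all integral exceptional cycles of a resolution.
It is additive over the points of \(X\).
It does not depend on the resolution, since under a blow-up \(\phi\) with exceptional curve \(E\) one has \(\chi(\phi^{\ast}l+kE)=\chi(l)+k(k+1)/2\).
On the minimal resolution \(K\) is nef.
Splitting a cycle there into its positive and negative parts gives \(\chi(l_+-l_-)=\chi(l_+)+\chi(-l_-)+l_+\cdot l_-\geq\chi(l_+)\).
Hence
\begin{equation}\label{eq:mpa}
-m(X)=\sum_x\max\{p_a(X,x)-1,\,0\}.
\end{equation}
The analytic weight only bounds \(\chi\) from below, so Theorem \ref{thm:main} does not control \(m\).
We will instead take limits of cycles.
On a semistable model these are defined only up to twisting by components of the special fiber, and the work lies in finding a good twist.

\subsection{The Semistable Model}

Let \(T\) be a small disc, so that \(\Xc\) is a normal threefold.
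Start from the resolution of Section \ref{subsec:disc} and apply semistable reduction \cite{KKMS}, as is done for deformations of surface germs in \cite{KSB}.
After a further base change, we obtain a projective resolution \(\Pi\colon Y\to\Xc\), an isomorphism off \(\Sigma\), whose special fiber
\[Y_0=\tX+W,\qquad W=\sum_iW_i,\]
is a reduced simple normal crossing divisor.
Here \(\tX\) resolves \(X_0\), and the \(W_i\) are projective surfaces lying over \(\Sigma_0\).
We still have the divisors \(H_v\).

We write line bundles additively and put \(K=K_Y\).
Since \(Y_0\) is principal, \(\tX\sim-W\).
The canonical bundle of \(\tX\) is thus \(K-W\), and the dualizing sheaf of \(W\) is \(K+W\).
We write \(\chi(W,L)\) for the Euler characteristic of \(L|_W\).

\begin{lemma}\label{lem:d}
The number \(d=h^0(W,K)\) equals \(\chi(W,W)\).
\end{lemma}
\begin{proof}
The higher direct images of \(K\) and \(K_{\tX}\) vanish.
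By the residue sequence, so do those of \(K+\tX\sim K-W\).
The restriction sequence for \(W\) then gives \(H^q(W,K)=0\) for \(q>0\).
So \(d=\chi(W,K)\), which equals \(\chi(W,W)\) by Serre duality.
\end{proof}

\begin{lemma}\label{lem:RR}
Let \(D\) be an integral combination of the \(H_v\) and the \(W_i\).
Let \(D_t\) and \(D_0\) be the exceptional cycles it cuts out on \(Y_t\), for \(t\neq0\), and on \(\tX\).
Then
\[\chi(D_0)=\chi(D_t)+\chi(W,W-D)-d.\]
\end{lemma}
\begin{proof}
For any line bundle \(L\) on \(Y\), we have \(L\cdot D\cdot Y_t=L\cdot D\cdot\tX+L\cdot D\cdot W\).
For \(D=H_v\) this is the constancy of degree in a flat family of compact curves, and for \(D=W_i\) both sides vanish.
The definition of \(\chi\), Lemma \ref{lem:d}, and Riemann--Roch on the Gorenstein surface \(W\) give
\begin{align*}
-2\chi(D_t)&=(D+K)\cdot D\cdot Y_t,\\
-2\chi(D_0)&=(D+K)\cdot D\cdot\tX-D\cdot W\cdot\tX,\\
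2\bigl(\chi(W,W-D)-d\bigr)&=(D+K)\cdot D\cdot W-D\cdot W\cdot W.
\end{align*}
Since \(D\cdot W\cdot(\tX+W)=0\), the last two lines add up to the first.
\end{proof}

\subsection{Choosing a Twist}

The procedure below is modeled on Laufer's computation sequences \cite{Laufer} and on the twisting used for limit linear series \cite{EH}.

\begin{proposition}\label{prop:twist}
For every line bundle \(L\) on \(Y\), there is a divisor \(Z\) supported on \(W\) such that
\[H^2(W,L-Z)=0\qquad\text{and}\qquad h^0(W,L-Z)\leq d.\]
In particular, \(\chi(W,L-Z)\leq d\).
\end{proposition}
\begin{proof}
We may assume \(W\neq\emptyset\).
Put \(B=K-L\).
We will construct divisors \(Z_k\) supported on \(W\), nonzero reduced divisors \(G_k\leq W\), and sections \(s_k\in H^0(G_k,B+Z_k)\) which are nonzero on every component of \(G_k\).
They will satisfy \(G_1=W\) and \(Z_k=Z_{k-1}+G_k\) for \(k\geq2\).

Because \(\Pi_{\ast}B\) is coherent of generic rank one, \(B\) has a generically nonzero section near \(W\).
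Let \(-Z_1\geq0\) be the part of its divisor supported on \(W\).
Dividing it out and restricting to \(W\) gives \(s_1\).
Given \(Z_{k-1}\), stop if \(H^0(W,B+Z_{k-1}+W)=0\).
Otherwise take a nonzero section, and let \(G_k\) be the sum of the components on which it does not vanish identically.
The section vanishes on \(W-G_k\), so it comes from a section \(s_k\) of \(B+Z_{k-1}+G_k\) on \(G_k\), as required.

We next show that the process stops.
Let \(A\) be a \(\Pi\)-ample line bundle.
The numbers \(A\cdot W_i\cdot W_j\) are nonnegative for \(i\neq j\), and positive when the two components meet.
Also \(A\cdot W_i\cdot W=-A\cdot W_i\cdot\tX\leq0\), with strict inequality when \(W_i\) meets \(\tX\).
Every connected component of \(W\) meets \(\tX\), because the fibers of \(\Pi\) are connected.
So the matrix \((A\cdot W_i\cdot W_j)\) is negative definite, and its inverse has nonpositive entries.
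We can therefore choose a divisor \(Z^{\ast}\geq0\) supported on \(W\) with
\begin{equation}\label{eq:barrier}
A\cdot W_i\cdot(B+Z^{\ast}+G)<0\qquad\text{for all \(i\) and all \(0\leq G\leq W\).}
\end{equation}
We claim that \(Z_k\leq Z^{\ast}\) for all \(k\), which holds for \(k=1\).
At a first failure, let \(G\leq G_k\) be the sum of the components on which \(Z_k\) exceeds \(Z^{\ast}\), necessarily by exactly one.
Then \(Z^{\ast}+G-Z_k\) is effective and contains no component of \(G\).
Multiplying \(s_k\) by its canonical section gives a nonzero section of \(B+Z^{\ast}+G\) on any component of \(G\), contradicting (\ref{eq:barrier}).
As the \(Z_k\) strictly increase, the process stops at some \(Z=Z_N\).
Serre duality then gives
\[H^2(W,L-Z)\cong H^0(W,B+Z+W)^{\ast}=0.\]

It remains to bound \(h^0\).
Let \(R_k\) be the sum of the components which occur in \(G_k\) but in no later \(G_j\).
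Write \(R_{<k}\) and \(R_{>k}\) for the corresponding partial sums.
Since \(G_1=W\), we have \(W=R_1+\cdots+R_N\).
The divisor
\[Z-Z_k-R_{>k}=\sum_{j>k}(G_j-R_j)\]
is effective and contains no component of \(R_k\).
So \(s_k\) yields a section
\[\sigma_k\in H^0(R_k,B+Z-R_{>k})\]
which is nonzero on every component of \(R_k\).
As \(R_k\) is reduced, multiplication by \(\sigma_k\) is injective on sections of line bundles.
Filtering \(\Oc_W\) with quotients \(\Oc_{R_k}(-R_{<k})\), we obtain
\[h^0(W,L-Z)\leq\sum_kh^0(R_k,L-Z-R_{<k})\leq\sum_kh^0\bigl(R_k,K-(W-R_k)\bigr).\]
The \(k\)th term on the right is the dimension of the subspace of \(H^0(W,K)\) of sections vanishing on every component outside \(R_k\).
These subspaces are linearly independent because \(W\) is reduced, so the sum is at most \(d\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pa}]
First let \(T\) be a disc, and take the semistable model above.
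Let \(l=\sum l_vE_v\) minimize \(\chi\) on \(Y_t\) for \(t\neq0\), and put \(H=\sum l_vH_v\).
Apply Proposition \ref{prop:twist} to \(L=-H\), and set \(D=H+Z+W\).
Then \(D_t=l\) and \(W-D=L-Z\), so Lemma \ref{lem:RR} gives
\[m(X_0)\leq\chi(D_0)\leq\chi(l)=m(X_t).\]

For a general base, suppose that \(m(X_t)<m(X_0)\) at points arbitrarily near \(0\).
Then this holds on one of the sets from Lemma \ref{lem:strata} which has \(0\) in its closure.
There is a holomorphic disc through \(0\) whose punctured disc maps into that set, and this contradicts the case just proved.
So \(m(X_0)\leq m(X_t)\) near \(0\), which by (\ref{eq:mpa}) is the displayed inequality of the theorem.

If \(p_a(X_0,o)\geq1\), that inequality implies \(p_a(X_t,x)\leq p_a(X_0,o)\) for each \(x\).
If \(p_a(X_0,o)=0\), then \(X_0\) is rational, and so is every \((X_t,x)\) by Proposition \ref{prop:usc} with \(u=0\).
\end{proof}

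\begin{thebibliography}{99}

\bibitem{ANsurf} T. \'Agoston and A. N\'emethi. Analytic lattice cohomology of surface singularities. arXiv:2108.12294.

\bibitem{ANhigh} T. \'Agoston and A. N\'emethi. The analytic lattice cohomology of isolated singularities. arXiv:2109.11266.

\bibitem{ANcurves} T. \'Agoston and A. N\'emethi. Analytic lattice cohomology of isolated curve singularities. arXiv:2301.08981.

\bibitem{Artin} M. Artin. On isolated rational singularities of surfaces. \emph{Amer. J. Math.}, 88:129--136, 1966.

\bibitem{Bjorner} A. Bj\"orner. Topological methods. In \emph{Handbook of Combinatorics}, pages 1819--1872. Elsevier, 1995.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{EH} D. Eisenbud and J. Harris. Limit linear series: basic theory. \emph{Invent. Math.}, 85:337--371, 1986.

\bibitem{Elkik} R. Elkik. Singularit\'es rationnelles et d\'eformations. \emph{Invent. Math.}, 47:139--147, 1978.

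\bibitem{GR} H. Grauert and O. Riemenschneider. Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen. \emph{Invent. Math.}, 11:263--292, 1970.

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat. \emph{Toroidal Embeddings I}. Lecture Notes in Math. 339. Springer, 1973.

\bibitem{KSB} J. Koll\'ar and N. I. Shepherd-Barron. Threefolds and deformations of surface singularities. \emph{Invent. Math.}, 91:299--338, 1988.

\bibitem{Laufer} H. B. Laufer. On rational singularities. \emph{Amer. J. Math.}, 94:597--608, 1972.

\bibitem{MT} M. Merle and B. Teissier. Conditions d'adjonction, d'apr\`es Du Val. In \emph{S\'eminaire sur les Singularit\'es des Surfaces}, Lecture Notes in Math. 777. Springer, 1980.

\bibitem{Nemethi} A. N\'emethi. Lattice cohomology of normal surface singularities. \emph{Publ. Res. Inst. Math. Sci.}, 44:507--543, 2008.

\bibitem{NS} A. N\'emethi and G. Schefler. Lattice homology of integrally closed submodules and Artin algebras. arXiv:2603.26189.

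\bibitem{NC} S. Niemi-Colvin. Invariance and naturality of knot lattice homology and homotopy. arXiv:2202.08941.

\bibitem{Takegoshi} K. Takegoshi. Relative vanishing theorems in analytic spaces. \emph{Duke Math. J.}, 52:273--279, 1985.

\bibitem{Vassiliev} V. A. Vassiliev. A geometric realization of the homology of classical Lie groups, and complexes \(S\)-dual to flag manifolds. \emph{St. Petersburg Math. J.}, 3:809--815, 1992.

\bibitem{Wagreich} P. Wagreich. Elliptic singularities of surfaces. \emph{Amer. J. Math.}, 92:419--454, 1970.

\bibitem{Zemke} I. Zemke. The equivalence of lattice and Heegaard Floer homology. arXiv:2111.14962.

\end{thebibliography}

\end{document}
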